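# Burgess's range for every modulus, and beyond

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $q_*$ be the largest cubefree divisor of $q$. We prove that every nonprincipal character modulo $q$ has power-saving cancellation on every interval of length $q_*^{1/4}q^{\varepsilon}$. This extends Burgess's range $q^{1/4+\varepsilon}$ from cubefree moduli to all moduli, and passes the exponent $1/4$ whenever $q/q_*$ exceeds a fixed power of $q$. For $q=p^3$ the exponent drops from $1/3$ to $1/6$. The main tool is a polynomial method in Witt coordinates, which replaces the estimation of complete sums to prime power moduli.

## 1. Introduction

### Known results

For a nonprincipal character $\chi$ modulo $q$, Burgess [2, 3] proved
$$\sum_{M<n\le M+N}\chi(n)\ll_{r,\varepsilon}N^{1-1/r}q^{(r+1)/(4r^2)+\varepsilon}\tag{1}$$
for $r\le3$, and for every $r$ when $q$ is cubefree. This gives a power saving for $N\ge q^{1/4+\varepsilon}$ in the cubefree case, but only for $N\ge q^{1/3+\varepsilon}$ in general. The obstacle is that the complete sums in the proof need not have square-root cancellation modulo $p^m$ when $m\ge3$.

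Norton [15] proved (1) for all $q$ and $r$ with an extra factor, which is $q^{3/(4r)}$ for primitive characters modulo $p^3$. Pollack's work on prime nonresidues [17] avoids this factor by a case division on the order of $\chi$. Kerr [11] made partial progress towards removing the cubefree restriction.

Shorter sums can be treated for special moduli, by the methods of Postnikov, Gallagher and Iwaniec (see [9, Ch. 12]), Graham–Ringrose [5] and Chang [4]. For $q=p^m$ these methods work within residue classes modulo $p$, so they need $N>p$. To my knowledge, no power saving uniform in $M$ was known for primitive characters modulo $p^m$ when $m\ge3$ and $N\le p$.

For sums starting at the origin, the situation changed in 2026. The zero-free half-plane of [16] implies Vinogradov's conjecture on the least nonresidue and supersedes the bounds of [17]. A proof of GRH has since been announced (see [14]). As far as I know, even GRH does not yield the range $q^{1/4+\varepsilon}$ for arbitrary $M$ and $q$. We use neither result.

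### New results

Put $q_*=\prod_{p\mid q}p^{\min(v_p(q),2)}$ and $e(t)=e^{2\pi it}$. All estimates are uniform in the real number $M$.

**Theorem 1.** *For every $\varepsilon>0$ there is $\delta>0$ such that, for every $q$, every nonprincipal character $\chi$ modulo $q$, and every $N\ge q_*^{1/4}q^\varepsilon$,*
$$\sum_{M<n\le M+N}\chi(n)\ll_\varepsilon Nq^{-\delta}.$$

| Modulus | Previous range | Theorem 1 |
|---|---|---|
| arbitrary $q$ | $N\ge q^{1/3+\varepsilon}$ | $N\ge q^{1/4+\varepsilon}$ |
| $q=p^3$ | $N\ge q^{1/3+\varepsilon}$ | $N\ge q^{1/6+\varepsilon}$ |
| $q=p^m$, fixed $m\ge3$ | required $N>q^{1/m}$ | $N\ge q^{1/(2m)+\varepsilon}$ |

We prove a stronger statement, which ignores small primes and allows a polynomial phase. Such phases were treated for prime or squarefree moduli in [4, 8].

**Theorem 2.** *Let $0<\eta\le1/10$ and let $D_0\ge0$ be an integer. There is $\delta>0$ with the following property. If $\chi$ is primitive modulo $q$, $P\in\mathbb R[X]$ has degree at most $D_0$, and*
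$$N\ge q^{5\eta}\prod_{p\mid q,\ p>q^\eta}p^{\min(v_p(q),2)/4},$$
*then*
$$\sum_{M<n\le M+N}\chi(n)e(P(n))\ll_{\eta,D_0}Nq^{-\delta}.$$

The method also applies to incomplete Kloosterman sums. Here too Postnikov's method needs $N>p$. For example, Korolev's uniform estimate [13] assumes $N\ge p^{15}$.

**Theorem 3.** *For every integer $m\ge1$ and every $\varepsilon>0$ there is $\delta>0$ such that, for $p$ prime, $p\nmid c$ and $N\ge p^{1/2+\varepsilon}$,*
$$\sum_{\substack{M<n\le M+N\\ p\nmid n}}e(c\bar n/p^m)\ll_{m,\varepsilon}Np^{-\delta},\qquad\text{where } n\bar n\equiv1 \pmod{p^m}.$$

**Corollary 4.** *Let $\chi$ modulo $q$ have order $k\ge2$. Consider the integers coprime to $q$ in any interval of length at least $q_*^{1/4}q^\varepsilon$. For some $\delta=\delta(\varepsilon)>0$, the character $\chi$ takes each $k$th root of unity on them with frequency $1/k+O_\varepsilon(q^{-\delta})$. Its values have discrepancy $O_\varepsilon(1/k+q^{-\delta})$ on the unit circle.*

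Our exponents $\delta$ are effective but small. We extend the range of cancellation in (1), and do not prove the inequality (1) itself for $r\ge4$. For prime $q$ we do not improve on Burgess.

### The method

Burgess's amplification reduces the problem to showing that $\sum_{b\le B}\chi(n+b)$ is large for few residues $n$, where $B$ is a small power of $q$. Take $q=p^m$ and fix $x=n\bmod p$. The restriction of a polynomial to this residue class, taken modulo $p^m$, will be called its *jet* at $x$. Distinct lifts $n$ of $x$ give distinct characters of the group of invertible jets. The $r$th powers of our sums are therefore Fourier coefficients of the distribution of the jet of $(X+b_1)\cdots(X+b_r)$.

We show that, for large $r$ and most $x$, this distribution is spread over almost the full size of the group. Parseval's identity then leaves room for very few large coefficients.

The spreading comes from Proposition 5. Its proof uses interpolation with multiplicities, as in Stepanov's method and in [6]. It then counts solutions of a differential equation by their initial conditions, as in the work of Kopparty [12] and Kalev–Ta-Shma [10] on multiplicity codes. The new step is to do this over $\mathbb Z/p^m$, by differentiating Witt coordinates. Heath-Brown's use of the truncated logarithm in [7] is a precursor.

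### Conventions

The symbols $\mathbb E$ and $\mathbb P$ refer to uniform measure on finite sets. For $R=\prod_{i=1}^d(X+c_i)^{\epsilon_i}$ with $\epsilon_i=\pm1$, we put $\chi(R(n))=\prod_i\chi^{\epsilon_i}(n+c_i)$, where $\chi^{-1}=\bar\chi$.

We use Weil's bound [9, Ch. 11] in the following form. If $\chi$ is nonprincipal modulo a prime $p$, and some $c_i$ is incongruent modulo $p$ to all the others, then $\sum_{n\bmod p}\chi(R(n))\ll_d p^{1/2}$.

## 2. Jets modulo prime powers

A *fraction* is an expression $f=F/G$ with $F,G\in\mathbb Z[X]$ and $G$ monic. Its degree is $\max(\deg F,\deg G)$. A bar denotes reduction modulo a prime $p$. Write $f^{[j]}=f^{(j)}/j!$. If $f$ has degree at most $d$, then $f^{[j]}=F_j/G^{j+1}$ with $F_j\in\mathbb Z[X]$ and $\deg F_j\le(j+1)d$.

Let $\mathbb F$ be a finite field of characteristic $p$. Let $\Lambda$ be the unramified extension of $\mathbb Z_p$ with residue field $\mathbb F$, and let $[\xi]\in\Lambda$ be the Teichmüller lift of $\xi\in\mathbb F$. We call $f$ *regular* at $\xi$ if $\bar G(\xi)\ne0$. For fixed $m\ge1$, its *jet* at such a point is
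$$J_\xi f=\big(f^{[j]}([\xi])\bmod p^{m-j}\big)_{0\le j<m}.$$
For $\xi\in\mathbb F_p$, the jet lies in $\mathcal R_{p,m}=\prod_{j<m}\mathbb Z/p^{m-j}$. Put $\kappa=1+m(m+1)/2$, so that $|\mathbb F_p\times\mathcal R_{p,m}|=p^\kappa$.

**Proposition 5.** *For each $m\ge1$ there is a constant $C(m)$ with the following property. Let $d\ge1$, $p>p_0(m,d)$ and $S\subset\mathbb F_p\times\mathcal R_{p,m}$. The fractions $f$ of degree at most $d$ satisfying*
$$\#\{x\in\mathbb F_p:\ f\text{ is regular at }x,\ (x,J_xf)\in S\}>4\kappa m^2d\,|S|^{1/\kappa}\tag{2}$$
*have at most $p^{C(m)}$ distinct reductions $\bar f\in\mathbb F_p(X)$.*

The essential point is that $C(m)$ does not depend on $d$.

### 2.1. Witt coordinates

Let $W_n(A)$ be the ring of Witt vectors $a=(a_0,\dots,a_{n-1})$ over a commutative ring $A$. Its operations are given by universal integer polynomials, determined by requiring each map
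$$w_k(a)=\sum_{i\le k}p^ia_i^{p^{k-i}}$$
to be a ring homomorphism. Give the $k$th coordinate weight $p^k$, and write $[c]=(c,0,\dots,0)$. We use these standard facts [1].

- **(W1)** The $k$th coordinate of $a\pm b$ is homogeneous of weight $p^k$ in $(a,b)$. That of $ab$ is homogeneous of weight $p^k$ in each of $a$ and $b$.
- **(W2)** $[c]a=(c^{p^k}a_k)_k$.
- **(W3)** If $A$ has characteristic $p$, the kernel $\mathfrak V$ of $a\mapsto a_0$ contains $p$ and satisfies $\mathfrak V^n=0$.
- **(W4)** $W_n(\mathbb F)=\Lambda/p^n$, and the two meanings of $[\xi]$ agree.

For a fraction $f=F/G$, the element $G([X])$ is invertible in $W_n(\mathbb F_p[X,1/\bar G])$ by (W3). We may therefore define
$$y_j(f)=f^{[j]}([X])\in W_{m-j}(\mathbb F_p[X,1/\bar G])\qquad(0\le j<m).$$

Introduce blocks of variables $Y_j=(Y_{j,0},\dots,Y_{j,m-j-1})$, and let $\mathcal A=\mathbb F_p[X,Y_0,\dots,Y_{m-1}]$. This ring has $\kappa$ variables. Give $X$ weight $1$ and $Y_{j,k}$ weight $p^k$. Degrees in $\mathcal A$ are always weighted degrees. For $H\in\mathcal A$, put
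$$H\langle f\rangle=H(X,y_0(f),\dots,y_{m-1}(f))\in\mathbb F_p(X).$$

**Lemma 6.** *Suppose $\deg f\le d$, $\deg H\le D$ and $H\langle f\rangle\ne0$. Then $H\langle f\rangle$ has at most $2m^2dD$ zeros, with multiplicity, at points of $\overline{\mathbb F}_p$ where $f$ is regular.*

*Proof.* Say that a Witt vector over $\mathbb F_p[X]$ has size at most $t$ if its $k$th coordinate has degree at most $tp^k$ for every $k$. By (W1), this condition is preserved by sums and differences, and size bounds add under multiplication. So $U([X])$ has size at most $\deg U$ for $U\in\mathbb Z[X]$.

By (W3), $([\bar G]-G([X]))^m=0$. Hence $[\bar G]^m=G([X])Z$, where $Z$ has size at most $(m-1)d$. With $\Delta=\bar G^{m^2}$, the vector
$$[\Delta]\,y_j(f)=[\bar G]^{m(m-j-1)}F_j([X])Z^{j+1}$$
has size at most $m^2d$. By (W2), $\Delta^DH\langle f\rangle$ is then a polynomial of degree at most $(m^2d+1)D$. ∎

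**Lemma 7.** *Let $f,g$ be regular at $\xi\in\mathbb F$, with $J_\xi f=J_\xi g$. Let $\mathcal O$ be the local ring of $\mathbb F[X]$ at $\xi$, and put $T=X-\xi$. Then the $k$th coordinate of the Witt vector $y_j(g)-y_j(f)$ lies in $T^{p^k}\mathcal O$.*

*Proof.* Put $h=g-f$ and $n=m-j$, and work in the $\Lambda$-algebra $W_n(\mathcal O)$. The ideal $I=[T]W_n(\mathcal O)+\mathfrak V$ contains both $p$ and $z=[X]-[\xi]$. Taylor's formula gives
$$h^{[j]}([X])\equiv\sum_{i<n}\binom{i+j}{j}h^{[i+j]}([\xi])\,z^i\pmod{z^n}.$$
By hypothesis $p^{n-i}$ divides $h^{[i+j]}([\xi])$. Thus $h^{[j]}([X])\in I^n$. By (W3), $I^n\subset[T]W_n(\mathcal O)$. Now apply (W2). ∎

Define derivations $E_j$ of $\mathcal A$ by Witt addition in the $j$th block:
$$H(X,Y_0,\dots,Y_j+[\tau],\dots,Y_{m-1})=H+\tau E_jH+O(\tau^2).$$
The operators $\partial_X,E_0,\dots,E_{m-1}$ commute, since they involve disjoint sets of variables. Each lowers degrees, by (W1).

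**Lemma 8.** *If $E_jH=0$, then every variable in the block $Y_j$ occurs in $H$ only with exponents divisible by $p$.*

*Proof.* Write $E=E_j$ and $Y_j=(Z_0,\dots,Z_{n-1})$. Over $\mathbb Z$ we have $w_k(Z+[\tau])=w_k(Z)+\tau^{p^k}$. Differentiating at $\tau=0$ and dividing by $p^k$ gives
$$EZ_0=1,\qquad EZ_k=-\sum_{i<k}Z_i^{p^{k-i}-1}EZ_i\quad(k\ge1).$$
Modulo the ideal $\mathfrak a=(Z_0^p,\dots,Z_{n-1}^p)$ only the term $i=k-1$ survives. Hence
$$EZ_k\equiv(-1)^k(Z_0\cdots Z_{k-1})^{p-1}\pmod{\mathfrak a}.\tag{3}$$

Let $\mathcal B$ be the subring generated by the $Z_k^p$ and the variables outside this block. The map $E$ is $\mathcal B$-linear. The ring $\mathcal A$ is free over $\mathcal B$, with basis
$$M_a=\prod_kZ_k^{a_k},\qquad a=\sum_{k<n}a_kp^k,\quad0\le a_k<p.$$
For $a\ge1$, the polynomial $EM_a$ is homogeneous of weight $a-1$. Therefore
$$EM_a\in c_aM_{a-1}+\sum_{b<a-1}\mathcal BM_b$$
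for some $c_a\in\mathbb F_p$. Reducing modulo $\mathfrak a$ and using (3) gives $c_a=(-1)^ka_k$, where $a_k$ is the lowest nonzero digit of $a$. So $c_a\neq0$, and this triangular form shows that $\ker E=\mathcal B$. ∎

Lemma 8 is where the carries in $\mathbb Z/p^m$ are used. The analogue of Proposition 5 over $\mathbb F_p[t]/(t^m)$ is false for $m\ge2$, as polynomials with coefficients in $\mathbb F_p$ show.

### 2.2. Proof of Proposition 5

We may assume $S\ne\emptyset$. Put
$$\mu=p^{m-1},\qquad\lambda=\lfloor|S|^{1/\kappa}\rfloor+1\le2|S|^{1/\kappa},\qquad D=\kappa\lambda\mu\le2\kappa p^m.$$

**Step 1: interpolation.** For a positive integer $t$, let $\mathcal V_t\subset\mathcal A$ be spanned by the monomials in which each variable of weight $w$ has exponent less than $t\mu/w$. Every weight divides $\mu$, so $\dim\mathcal V_t=t^\kappa\dim\mathcal V_1$.

For each $(x,y)\in S$, choose $g\in\mathbb Z[X]$ with $J_xg=y$. Given $H\in\mathcal V_\lambda$, form
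$$H\big(X,\ y_0(g)+U_0,\ \dots,\ y_{m-1}(g)+U_{m-1}\big),$$
where the $U_j$ are new blocks of variables and the sums are Witt sums. Expand this as a polynomial in $T=X-x$ and the $U_{j,k}$, with weights $1$ and $p^k$. Require every monomial of weight less than $\mu$ to have coefficient zero.

This imposes at most $\dim\mathcal V_1$ linear conditions for each point of $S$. Since $\lambda^\kappa>|S|$, there is a nonzero solution $H$. Its degree is at most $D$.

If $(x,J_xf)\in S$, substitute $U_j=y_j(f)-y_j(g)$. By Lemma 7, $H\langle f\rangle$ vanishes to order at least $\mu$ at $x$. If $f$ satisfies (2), this gives more than $2m^2dD$ zeros. Lemma 6 then forces
$$H\langle f\rangle=0.\tag{4}$$
It remains to count the reductions of fractions of degree at most $d$ satisfying (4).

**Step 2: a nondegenerate equation.** Let $\mathcal H$ be the set of nonzero polynomials obtainable from $H$ by repeatedly applying $\partial_X,E_0,\dots,E_{m-1}$ and extracting $p$th roots of nonconstant $p$th powers. For large $p$ we have $D<p^{m+1}$, so at most $m$ roots can be extracted. Since the derivations commute,
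$$|\mathcal H|\le(m+1)(D+1)^{(m+1)^2}=p^{O_m(1)}.$$

Given $f$ satisfying (4), choose $K\in\mathcal H$ of least degree with $K\langle f\rangle=0$. It is nonconstant. We claim that some $E_jK$ is nonzero.

Otherwise, by Lemma 8, $K$ is a polynomial in $X$ and the $Y_{j,k}^p$. Differentiating $K\langle f\rangle=0$ gives $(\partial_XK)\langle f\rangle=0$, so $\partial_XK=0$ by minimality. Then $K$ is a $p$th power, and its $p$th root contradicts minimality. This proves the claim.

Let $j_0$ be the largest index with $E_{j_0}K\ne0$. By minimality, $(E_{j_0}K)\langle f\rangle\ne0$. Take $\mathbb F=\mathbb F_{p^{m+1}}$. For $p>p_0(m,d)$, this field has more than $2m^2dD+d$ elements. By Lemma 6, we can choose $\xi\in\mathbb F$ at which $f$ is regular and $(E_{j_0}K)\langle f\rangle$ does not vanish.

Attach to $f$ the triple $(K,\xi,J_\xi f)$. The number of possible triples is at most $|\mathcal H||\mathbb F|^\kappa=p^{O_m(1)}$.

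**Step 3: the triple determines $\bar f$.** Suppose $f$ and $g$ have the same triple, but $h=\bar g-\bar f\ne0$. Let $\nu$ be the order of $h$ at $\xi$. The jets agree, so $\nu\ge m$. Also $\nu\le2d<p$. Thus, for each $j<m$, the function $v_j=h^{[j]}$ has order exactly $\nu-j\ge1$ at $\xi$.

With $T=X-\xi$, Lemma 7 gives
$$y_j(g)=y_j(f)+[v_j]\quad\text{in }W_{m-j}(\mathcal O/T^p).$$
The coordinates of $y_j(f)$ and $y_j(g)$ agree modulo $T$, so their $p$th powers agree modulo $T^p$. By Lemma 8, the blocks with $j>j_0$ enter $K$ only through these $p$th powers. Expanding in the remaining blocks gives
$$0=K\langle g\rangle-K\langle f\rangle\equiv\sum_{j\le j_0}v_j\,(E_jK)\langle f\rangle\pmod{(v_0,\dots,v_{j_0})^2+(T^p)}.$$
The term $j=j_0$ has order exactly $\nu-j_0$. Every other term, and every element of the ideal, has greater order. This is a contradiction. ∎

## 3. Large values of very short sums

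Fix $\eta,\sigma\in(0,1)$ and $d\ge1$. Implied constants may depend on them, and $q$ is sufficiently large.

Let $s\le q$ be a positive integer whose prime factors all exceed $q^\eta$. It has at most $1/\eta$ prime factors, counted with multiplicity. Write $s=uv$, where $u$ is the product of the primes dividing $s$ exactly once. Let $k$ be the product of the distinct primes dividing $v$. Put
$$B=\lfloor q^\eta\rfloor,\qquad R(X)=\prod_{i=1}^d(X+c_i)^{\epsilon_i},$$
where $\epsilon_i=\pm1$ and the integers $c_i$ are distinct modulo every prime dividing $s$. All estimates are uniform in $s$ and $R$.

Identify $y\in\mathcal R_{p,m}$ with $\sum_jy_jp^jT^j\in(\mathbb Z/p^m)[T]$. These polynomials form a ring, and $y$ is a unit exactly when $p\nmid y_0$. Under this identification $J_xf=f([x]+pT)\bmod p^m$, so $J_x$ is multiplicative. Put
$$\mathcal R=\prod_{p^m\parallel v}\mathcal R_{p,m},\qquad\Gamma=\mathcal R^\times.$$

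Let $f$ be a product of factors $(X+c)^{\pm1}$. Call $x\in\mathbb Z/k$ *admissible* for $f$ if each $x+c$ is a unit modulo $k$. The local jets then define an element $J_xf\in\Gamma$. If $x$ is not admissible, we set $\psi(J_xf)=0$ for every character $\psi\in\widehat\Gamma$.

**Proposition 9.** *There is $\delta=\delta(\eta,\sigma,d)>0$ with the following property. Let $\chi_u$ be primitive modulo $u$. There is a set $\mathcal X\subset\mathbb Z/k$ with $|\mathcal X|\ll kq^{-\delta}$ such that, for each $x\notin\mathcal X$, at most $O(q^\sigma u^{1/2})$ pairs $(w,\psi)\in\mathbb Z/u\times\widehat\Gamma$ satisfy*
$$\big|\mathbb E_{1\le b\le B}\ \chi_u(R(w+b))\,\psi(J_xR(X+b))\big|\ge q^{-\delta}.\tag{5}$$

*Proof.* Let $\kappa_0$ and $C_0$ be the maxima of $\kappa$ and $C(m)$ over $m\le1/\eta$. Put $r=\lceil(\kappa_0+C_0+1)/\eta\rceil$. For $\mathbf b\in\{1,\dots,B\}^r$, define
$$f_{\mathbf b}(X)=\prod_{j=1}^rR(X+b_j).$$
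This is a fraction of degree at most $rd$.

**Step 1: for $p\mid s$, at most $r!$ tuples have the same reduction $\bar f_{\mathbf b}$.** With $\zeta=e(1/p)$,
$$\sum_{a\in\mathbb F_p}\operatorname{ord}_{X=-a}(\bar f_{\mathbf b})\,\zeta^a=\Big(\sum_i\epsilon_i\zeta^{c_i}\Big)\Big(\sum_j\zeta^{b_j}\Big).$$
Every rational linear relation among the $\zeta^a$ has all its coefficients equal. Since $d<p$, the first factor is nonzero. So $\bar f_{\mathbf b}$ determines the second factor, and hence the multiset of the $r$ residues $b_j\bmod p$. The claim follows because $B<p$.

**Step 2: popular jets are rare.** Call $(x,y)\in\mathbb Z/k\times\mathcal R$ *heavy* if
$$\mathbb P_{\mathbf b}(x\text{ is admissible for }f_{\mathbf b},\ J_xf_{\mathbf b}=y)>q^{\sigma/2}/|\mathcal R|.$$
Let $\rho(x)$ be the proportion of $\mathbf b$ for which $x$ is admissible and $(x,J_xf_{\mathbf b})$ is heavy. We claim that
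$$\mathbb E_x\,\rho(x)\ll q^{-2\gamma},\qquad\gamma=\sigma\eta/(4\kappa_0).\tag{6}$$

If $k=1$, there are no heavy pairs. Otherwise write $v=p_1^{m_1}\cdots p_t^{m_t}$, and put $\Omega_i=\mathbb F_{p_i}\times\mathcal R_{p_i,m_i}$ and $\theta=q^{-\sigma/(2t)}$. The heavy pairs form a set $S_t\subset\Omega_1\times\dots\times\Omega_t$ of density at most $\theta^t$.

For $i=t,\dots,1$, let $S_{i-1}$ consist of the points of $\Omega_1\times\dots\times\Omega_{i-1}$ whose fibre in $S_i$ has density greater than $\theta$ in $\Omega_i$. Then $S_i$ has density at most $\theta^i$, and $S_0$ is empty. Consequently, for each $(z_1,\dots,z_t)\in S_t$ there is an $i$ such that the fibre of $S_i$ over $(z_1,\dots,z_{i-1})$ contains $z_i$ and has density at most $\theta$.

Apply Proposition 5, with degree $rd$, to every fibre of density at most $\theta$. There are $O(q^{\kappa_0})$ such fibres, and each has at most $q^{C_0}$ exceptional reductions. By Step 1, the proportion of $\mathbf b$ giving any exceptional reduction is
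$$\ll q^{\kappa_0+C_0}B^{-r}\ll q^{-1}.$$

Now fix any other $\mathbf b$ and an index $i$. The residue of $x$ modulo $p_1\cdots p_{i-1}$ determines the relevant fibre. If that fibre has density at most $\theta$, Proposition 5 shows that the $i$th component of $(x,J_xf_{\mathbf b})$ lies in it for a proportion $O(\theta^{1/\kappa_0})$ of the residues $x\bmod p_i$. Summing over $i$ proves (6), since $t\le1/\eta$.

Define $\mathcal X=\{x:\rho(x)>q^{-\gamma}\}$. By (6), $|\mathcal X|\ll kq^{-\gamma}$.

**Step 3: Parseval.** Fix $x\notin\mathcal X$. Call $\mathbf b$ *light* if $x$ is admissible for $f_{\mathbf b}$ and $(x,J_xf_{\mathbf b})$ is not heavy. The $r$th power of the average in (5) differs by at most $q^{-\gamma}$ from
$$V(w,\psi)=B^{-r}\sum_{\mathbf b\text{ light}}\chi_u(f_{\mathbf b}(w))\,\psi(J_xf_{\mathbf b}).$$
Orthogonality on $\Gamma$ gives
$$\sum_{w,\psi}|V(w,\psi)|^2=\frac{|\Gamma|}{B^{2r}}\sum_{\substack{\mathbf b,\mathbf b'\text{ light}\\J_xf_{\mathbf b}=J_xf_{\mathbf b'}}}\ \sum_{w\bmod u}\chi_u(f_{\mathbf b}(w))\,\overline{\chi_u(f_{\mathbf b'}(w))}.$$
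By the definition of lightness, at most $B^{2r}q^{\sigma/2}/|\mathcal R|$ pairs $(\mathbf b,\mathbf b')$ occur.

Form a graph on the $2r$ entries of $(\mathbf b,\mathbf b')$ by joining two entries when their difference is congruent to some $c_i-c_j$ modulo some $p\mid u$. If there is an isolated vertex, Weil's bound and the Chinese remainder theorem make the inner sum $O(u^{1/2})$.

Otherwise the graph has at most $r$ components. Since $B<p$ for every $p\mid u$, one entry in a component leaves $O(1)$ choices for the others. So there are only $O(B^r)$ such pairs. As $|\Gamma|\le|\mathcal R|\le q^{\kappa_0}$, we obtain
$$\sum_{w,\psi}|V(w,\psi)|^2\ll q^{\sigma/2}u^{1/2}+|\Gamma|uB^{-r}\ll q^{\sigma/2}u^{1/2}.$$
Take $\delta=\min(\gamma/2,\sigma/4)/r$. Then (5) implies $|V(w,\psi)|\gg q^{-\sigma/4}$, and the proposition follows. ∎

**Corollary 10.** *Let $\chi_s=\chi_u\chi_v$ be primitive modulo $s$, and let $\delta$ and $\mathcal X$ be as above. At most $O(q^\sigma ku^{1/2})$ residues $n\bmod s$ satisfy*
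$$n\bmod k\notin\mathcal X\qquad\text{and}\qquad\big|\mathbb E_{1\le b\le B}\,\chi_s(R(n+b))\big|\ge q^{-\delta}.$$

*Proof.* Fix $x\notin\mathcal X$, and write $\chi_v=\prod_{p\mid k}\chi_p$. For $n\equiv x\pmod k$, write $n=[x]+pt_p$ in $\mathbb Z_p$ for each $p\mid k$. Define a character $\psi_n$ of $\Gamma$ by evaluating the $p$-component at $T=t_p$, applying $\chi_p$, and multiplying over $p$. Then $\psi_n(J_xf)=\chi_v(f(n))$. By Proposition 9, it suffices to show that $\psi_n$ determines $n\bmod v$.

Suppose $n\equiv n'\equiv x\pmod k$, $p^m\parallel v$, and $a=v_p(n'-n)<m$. Consider the element of $\Gamma$ whose $p$-component is the jet of $1+cp^{m-1-a}(X-n)$, with $c\in\mathbb Z$, and whose other components are $1$. On this element $\psi_n$ equals $1$, while $\psi_{n'}$ equals $\chi_p(1+cp^{m-1-a}(n'-n))$. By primitivity, the latter differs from $1$ for some $c$. ∎

## 4. Amplification and differencing

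The first lemma is Burgess's counting argument.

**Lemma 11.** *Let $I$ be the set of integers in $(M,M+N]$, and let $2\le A\le N$. Let $\mathcal P$ be a set of $\gg A/\log q$ primes in $(A,2A]$, none dividing $\ell$. For every $\mathcal E\subset\mathbb Z/\ell$,*
$$\mathbb P_{n\in I,\,a\in\mathcal P}(n/a\bmod\ell\in\mathcal E)\ll(\log q)\Big(\frac{|\mathcal E|}{\ell}+\frac{|\mathcal E|}{AN}\Big)^{1/2}.$$

*Proof.* By Cauchy–Schwarz, it suffices to show that $na'\equiv n'a\pmod\ell$ has $O((AN)^2/\ell+AN)$ solutions. Those with $a=a'$ number $O(AN(N/\ell+1))$. For fixed $a\ne a'$, the integer $na'-n'a$ lies in an interval of length $4AN$. This interval contains $O(AN/\ell+1)$ multiples of $\ell$, and each arises from $O(N/A)$ pairs $(n,n')$. ∎

We remove small primes by a form of the differencing in [4, 5]. Let $h=(h_1,\dots,h_L)$ range over a product of finite sets. Call a function of $h$ *degenerate* if it equals $U_1\cdots U_L$, where $|U_i|\le1$ and $U_i$ does not depend on $h_i$. Products of degenerate functions are degenerate.

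For degenerate $U$ and any $F$, applying Cauchy–Schwarz once in each variable gives the standard box inequality
$$|\mathbb E_hF(h)U(h)|^{2^L}\le\mathbb E_{h^0,h^1}\prod_{\omega\in\{0,1\}^L}\mathcal C^{|\omega|}F(h_1^{\omega_1},\dots,h_L^{\omega_L}),\tag{7}$$
where $\mathcal C$ denotes complex conjugation.

For variables $z$ and $t=(t_i)$, indexed by a nonempty finite set, put
$$\mathcal N=\prod_{|\omega|\text{ even}}(z+\omega\cdot t),\qquad\mathcal D=\prod_{|\omega|\text{ odd}}(z+\omega\cdot t),$$
with $\omega$ running over vectors of zeros and ones. These products agree when any $t_i$ is zero. Hence
$$\mathcal N-\mathcal D=\Phi(z,t)\prod_it_i\qquad\text{for some }\Phi\in\mathbb Z[z,t].\tag{8}$$

**Lemma 12.** *Let $\chi_0$ be a character whose modulus divides $d_1\cdots d_L$, and let $P\in\mathbb R[X]$ have degree less than $L$. For all integers $n$ and $a$, the function*
$$h\mapsto\chi_0\Big(n+a\sum_id_ih_i\Big)\,e\Big(P\Big(n+a\sum_id_ih_i\Big)\Big)$$
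*is degenerate.*

*Proof.* Every monomial in the phase omits some $h_i$, so the exponential is degenerate.

For a prime power component $\chi_p$ of $\chi_0$, let $\mathcal I=\{i:p\mid d_i\}$. Put $z=n+a\sum_{i\notin\mathcal I}d_ih_i$, and $t_i=ad_ih_i$ for $i\in\mathcal I$. The modulus of $\chi_p$ divides $\prod_{i\in\mathcal I}t_i$. If $p\nmid z$, then (8) gives
$$\chi_p\Big(z+\sum_{i\in\mathcal I}t_i\Big)=\prod_{\omega\ne(1,\dots,1)}\chi_p^{\pm1}(z+\omega\cdot t),$$
with signs depending only on $\omega$. If $p\mid z$, both sides vanish. Each factor on the right omits some $h_i$. ∎

## 5. Proof of Theorem 2

We may assume that $q$ is large. By subdividing the interval, we may also assume that $N$ is at most twice its stated lower bound. Let $I$ be the set of integers in the interval, and put
$$\Theta=\mathbb E_{n\in I}\,\chi(n)e(P(n)),\qquad L=\lceil2/\eta\rceil+D_0+2.$$
We must bound $\Theta$ by a negative power of $q$.

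Any divisor of $q$ with no prime factor above $q^\eta$ can be written as $d_1\cdots d_L$ with every $d_i\le q^\eta$. To see this, start from its prime factors and merge two factors whenever their product is at most $q^\eta$. At most $2/\eta+1$ factors remain, and we pad with ones.

Let $s=\prod_{p>q^\eta}p^{v_p(q)}$.

### 5.1. The main case: $s>1$

Use the notation $u,v,k,B$ of Section 3, and factor $q/s=d_1\cdots d_L$ as above. Let $\chi_s$ be the component of $\chi$ modulo $s$. Put $A=Nq^{-3\eta}\ge q^{2\eta}$, and let $\mathcal P$ be the set of primes in $(A,2A]$ not dividing $s$.

The hypothesis reads $N\ge q^{5\eta}(uk^2)^{1/4}$. Also $s\ge uk^2>q^\eta$. Thus
$$AN\ge q^{7\eta}ku^{1/2},\qquad s\ge q^{\eta/2}ku^{1/2}.\tag{9}$$

Shift $n$ by $a(b+\sum_id_ih_i)$, where $a\in\mathcal P$ and $1\le b,h_i\le B$. Each shift is $O(Nq^{-\eta})$, so it changes $\Theta$ by $O(q^{-\eta})$. Average over the shifts. For fixed $n,a,b$, apply (7), using Lemma 12 to remove the phase and the component of $\chi$ modulo $q/s$. Hölder's inequality then gives
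$$|\Theta|^{2^L}\ll q^{-\eta}+\mathbb E_{h^0,h^1}\,\mathbb E_{n\in I,\,a\in\mathcal P}\,\big|\mathbb E_b\,\chi_s(R_h(n/a+b))\big|.\tag{10}$$
Here $n/a$ is taken modulo $s$, and
$$R_h(X)=\prod_{\omega\in\{0,1\}^L}\Big(X+\sum_id_ih_i^{\omega_i}\Big)^{(-1)^{|\omega|}}.\tag{11}$$

Every prime $p\mid s$ exceeds $B$ and is coprime to the $d_i$. So two given shifts in (11) are congruent modulo $p$ with probability at most $1/B$. Apart from a proportion $O(1/B)$ of the pairs $(h^0,h^1)$, Corollary 10 therefore applies to $R_h$, with $d=2^L$ and $\sigma=\eta/4$.

Fix such a pair. By Lemma 11 with $\ell=k$, together with (9),
$$\mathbb P(n/a\bmod k\in\mathcal X)\ll q^{-\delta/2}\log q.$$
By Lemma 11 with $\ell=s$, again with (9), the probability that $n/a$ is one of the $O(q^{\eta/4}ku^{1/2})$ residues counted in Corollary 10 is $O(q^{-\eta/8}\log q)$.

For all remaining $(n,a)$, the inner average in (10) has modulus less than $q^{-\delta}$. Hence the right side of (10) is bounded by a negative power of $q$, as required.

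### 5.2. The smooth case: $s=1$

This case is in the spirit of [4, 5]. We give a direct proof.

Let $q_1$ be the product of the primes dividing $q$ exactly once. Either $q_1\ge q^{1/4}$, or
$$\prod_pp^{\lfloor v_p(q)/2\rfloor}\ge(q/q_1)^{1/3}\ge q^{1/4}.$$
All prime factors of $q$ are at most $q^\eta$. So there is an integer $\ell$ with $q^\eta<\ell\le q^{2\eta}$ such that $\ell\mid q_1$ or $\ell^2\mid q$. Recall that $N\ge q^{5\eta}$.

**Case $\ell\mid q_1$.** Factor $q/\ell=d_1\cdots d_L$, and shift by $\sum_id_ih_i$ with $1\le h_i\le\ell$. Let $\chi_\ell$ be the component of $\chi$ modulo $\ell$. Apply (7) and Lemma 12, and divide $I$ into complete periods modulo $\ell$ and a short remainder. This gives
$$|\Theta|^{2^L}\ll q^{-\eta}+\big|\mathbb E_{n\bmod\ell}\,\mathbb E_{h^0,h^1}\,\chi_\ell(R_h(n))\big|.$$
The last average factors over the primes $p\mid\ell$. The shifts in (11) are distinct modulo $p$ with probability $1-O(1/p)$, and then Weil's bound applies. Each local factor is therefore $O(p^{-1/2})$. By the divisor bound, their product is $O(\ell^{-1/3})$.

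**Case $\ell^2\mid q$.** Factor $q/\ell^2=d_1\cdots d_L$, and put $d_0=\ell$. Shift by $\sum_{i=0}^Ld_ih_i$ with $1\le h_i\le\ell$. These shifts are $O(q^{4\eta})$.

Let $\chi'$ be the component of $\chi$ at the primes dividing $\ell$. Applying (7) and Lemma 12 with $L+1$ variables gives
$$|\Theta|^{2^{L+1}}\ll q^{-\eta}+\mathbb E_{n\in I}\,\mathbb E_{h^0,h^1}\,\chi'(\mathcal N)\overline{\chi'(\mathcal D)}.$$
Here $\mathcal N$ and $\mathcal D$ are evaluated at $z=n+\sum_id_ih_i^0$ and $t_i=d_i\beta_i$, where $\beta_i=h_i^1-h_i^0$.

Since $\ell^2\mid q$, the map $y\mapsto\chi'(1+(q/\ell)y)$ is an additive character $e(cy/\ell)$. Primitivity gives $(c,\ell)=1$. By (8), the summand vanishes unless $(\mathcal D,\ell)=1$, and in that case it equals
$$e\big(c\,\beta_0\beta_1\cdots\beta_L\,\Phi\,\mathcal D^{-1}/\ell\big).$$
Modulo $\ell$, neither $\Phi$ nor $\mathcal D$ depends on $h_0^1$. Averaging over this variable gives
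$$|\Theta|^{2^{L+1}}\ll q^{-\eta}+\mathbb P(\ell\mid\beta_1\cdots\beta_L\Phi).$$
Since $N\ge\ell$, we may take $z,\beta_1,\dots,\beta_L$ here to be independent and uniform modulo $\ell$.

The event on the right forces some divisor $g\ge\ell^{1/(L+1)}$ of $\ell$ to divide one of $\beta_1,\dots,\beta_L,\Phi$. Clearly $\mathbb P(g\mid\beta_i)=1/g$. To treat $\Phi$, expand at $z=\infty$:
$$\log(\mathcal N/\mathcal D)=-L!\,t_0\cdots t_L\,z^{-L-1}+O(z^{-L-2}).$$
So $\Phi$ has degree $\nu=2^L-L-1\ge1$ in $z$, with leading coefficient $-L!$.

If $p^a\mid\Phi$, then $z$ lies within $p$-adic distance $(p^{-a}/|L!|_p)^{1/\nu}$ of one of the $\nu$ roots of $\Phi$. Hence
$$\mathbb P(g\mid\Phi)\ll g^{-1/\nu}\prod_{p\mid g}\nu.$$
Summing over $g$ and using the divisor bound gives a negative power of $\ell$. This completes the proof of Theorem 2. ∎

## 6. The remaining proofs

**Proof of Theorem 1.** We may assume $\varepsilon\le1$. Let $\chi$ be induced by the primitive character $\chi^*$ of conductor $q_0>1$. Möbius inversion gives
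$$\Big|\sum_{M<n\le M+N}\chi(n)\Big|\le\sum_{g\mid q}\Big|\sum_{M/g<n\le(M+N)/g}\chi^*(n)\Big|.$$
If $g>q^{\varepsilon/2}$ or $q_0\le q^{\varepsilon/2}$, the inner sum is $O(Nq^{-\varepsilon/2})$, by the trivial bound or by periodicity.

Otherwise $N/g\ge(q_0)_*^{1/4}q_0^{\varepsilon/2}$. Theorem 2 with $\eta=\varepsilon/10$ then bounds the inner sum by $O(Nq_0^{-\delta})=O(Nq^{-\varepsilon\delta/2})$. The divisor bound finishes the proof. ∎

**Proof of Corollary 4.** An interval of length $N$ contains $N\varphi(q)/q+O(\tau(q))$ integers coprime to $q$. Apply Theorem 1 to $\chi,\chi^2,\dots,\chi^{k-1}$. Orthogonality gives the first assertion, and the Erdős–Turán inequality gives the second. The factors $q/\varphi(q)$ and $\log k$ are absorbed by decreasing $\delta$. ∎

**Proof of Theorem 3.** We may assume that $\varepsilon\le1/4$, that $p$ is large, and that $N\le2p^{1/2+\varepsilon}$. Apply Proposition 9 with
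$$q=s=p^{m+1},\qquad R=X,\qquad q^\eta=p^{\varepsilon/3},\qquad q^\sigma=p^\varepsilon.$$
Thus $u=1$, $k=p$ and $\Gamma=\mathcal R_{p,m+1}^\times$.

Put $A=Np^{-2\varepsilon/3}$, and let $a$ range over the primes in $(A,2A]$. Shifting $n$ by $ab$, with $1\le b\le B$, changes the sum by $O(Np^{-\varepsilon/3})$. It therefore suffices to obtain a power saving for
$$\mathbb E_{n,a}\,\big|\mathbb E_b\,e\big(c\,\overline{(n+ab)}/p^m\big)\big|,\tag{12}$$
where terms with $p\mid n+ab$ are taken to be zero.

Let $z=n/a\in\mathbb Z_p$ and $x=z\bmod p$. By Taylor's formula, the jet $J_xf\in\mathcal R_{p,m+1}$ determines both $f(z)$ and $f'(z)$ modulo $p^m$. Hence
$$\psi_{n,a}(J_xf)=e\Big(\frac{c\,a^{-1}f'(z)f(z)^{-1}\bmod p^m}{p^m}\Big)$$
defines a character of $\Gamma$. Its value at the jet of $X+b$ is the summand in (12).

Its value at the jet of $1+p^{m-1}(X-[x])$ is $e(c\bar a/p)$. So the pair $(x,\psi_{n,a})$ determines $a$ modulo $p$, and then $n$ modulo $p$. Since $2A$ and $N$ are less than $p$, it determines $(n,a)$.

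By Proposition 9, at most $O(p^{1+\varepsilon})$ pairs $(n,a)$ with $x\notin\mathcal X$ have an inner average of modulus at least $q^{-\delta}$. As $AN\ge p^{1+4\varepsilon/3}$, they form a proportion $O(p^{-\varepsilon/3}\log p)$ of all pairs. By Lemma 11, the pairs with $x\in\mathcal X$ form a proportion $O(q^{-\delta/2}\log q)$. Thus (12) is bounded by a negative power of $p$. ∎
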